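\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ball}{\operatorname{Ball}}
\newcommand{\BB}{\mathcal B}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\EE}{\mathcal E}
\newcommand{\mm}{\mathsf m}
\newcommand{\ovt}{\,\overline{\otimes}\,}

\begin{document}

\title{Quasi-cocycles and prime II$_1$ factors without exactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a countable nonamenable group with an unbounded quasi-cocycle into a multiple of its regular representation. We show that two commuting diffuse subalgebras of a corner of $L\Gamma$ never generate a subalgebra of finite index. In particular, $L\Gamma$ is prime when $\Gamma$ is icc. This proves a conjecture of Chifan, Kida and Pant for regular coefficients, and removes the exactness hypothesis from the corresponding case of a recent theorem of Chifan. We also obtain primeness of the factors of all free ergodic probability measure preserving actions of $\Gamma$, and unique prime factorization for products of such groups.
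\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a countable group and let $\pi$ be an orthogonal representation of $\Gamma$ on a Hilbert space $\KK$. A map $q:\Gamma\to\KK$ is a quasi-cocycle if its defect
\[
D=\sup_{g,h\in\Gamma}\|q(gh)-q(g)-\pi_gq(h)\|
\]
is finite. We denote by $\mathcal D$ the class of countable nonamenable groups which have an unbounded quasi-cocycle into $\ell^2(\Gamma)^{\oplus\infty}$. Membership in $\mathcal D$ is a weak, cohomological form of negative curvature. The class contains Thom's class $\mathcal D_{\rm reg}$ \cite{thom}, and thereby all groups with positive first $\ell^2$-Betti number and all acylindrically hyperbolic groups \cite{hullosin}. A group in $\mathcal D$ is never a direct product of two infinite groups, and one would like to know whether its von Neumann algebra is equally indecomposable.

A II$_1$ factor is prime if it is not a tensor product of two II$_1$ factors. The first examples were the free group factors, by work of Popa \cite{popaorth} in the uncountable case and of Ge \cite{ge} in the countable case. Ozawa proved primeness for all icc hyperbolic groups \cite{ozawa}. Popa then gave a spectral gap proof for free groups \cite{popagap}, and Peterson used derivations to treat the icc groups in $\mathcal D$ for which $q$ is a genuine cocycle \cite{peterson}.

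Quasi-cocycles were brought into the subject by Chifan and Sinclair \cite{cs}. Chifan, Sinclair and Udrea asked whether exact icc groups in $\mathcal D$ have prime factors \cite{csu}. Chifan, Kida and Pant made a stronger conjecture, with no exactness assumption \cite[Section 1.1]{ckp}. It says that if $\Gamma$ is nonamenable and has an unbounded quasi-cocycle into a mixing representation weakly contained in the regular representation, then two commuting diffuse subalgebras of a corner of $L\Gamma$ generate a subalgebra of infinite index. They verified it for certain iterated extensions of hyperbolic groups and free products. Very recently, Chifan proved the conjecture for all \emph{exact} groups, together with versions for actions and for products \cite{chifan}.

In this article we prove the conjecture for every group in $\mathcal D$, exact or not.

\begin{thma}[Corollary \ref{cor:index} below]
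Let $\Gamma\in\mathcal D$, let $p\in L\Gamma$ be a nonzero projection, and let $P,Q\subset pL\Gamma p$ be commuting diffuse von Neumann subalgebras. Then $P\vee Q$ has infinite index in $pL\Gamma p$. In particular, if $\Gamma$ is icc, then $L\Gamma$ is prime.
\end{thma}

The same argument applies to group measure space constructions.

\begin{thma}[Corollary \ref{cor:actions} below]
If $\Gamma\in\mathcal D$ and $\Gamma\curvearrowright(X,\mu)$ is free, ergodic and probability measure preserving, then $L^\infty(X)\rtimes\Gamma$ is prime.
\end{thma}

It also gives unique prime factorization in the sense of Ozawa and Popa \cite{op}. For groups $\Gamma_1,\ldots,\Gamma_k$ and $I\subset\{1,\ldots,k\}$ we write $\Gamma_I=\prod_{i\in I}\Gamma_i$.

\begin{thma}[Corollary \ref{cor:upf} below]
Let $\Gamma_1,\ldots,\Gamma_k\in\mathcal D$ be icc, and suppose that $L(\Gamma_1\times\cdots\times\Gamma_k)=P\ovt Q$ for II$_1$ factors $P$ and $Q$. Then there are a partition $\{1,\ldots,k\}=I\sqcup J$ into nonempty sets and $t>0$ such that, up to unitary conjugacy, $P=(L\Gamma_I)^t$ and $Q=(L\Gamma_J)^{1/t}$.
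\end{thma}

The difficulty without exactness is the following. The deformation given by a quasi-cocycle is approximately bimodular only over the reduced $C^*$-algebra, while the nonamenability of $Q$ is witnessed by elements of the von Neumann algebra. The standard way to pass from one to the other, going back to \cite{ozawa}, is local reflexivity, which exactness supplies. We replace it by two statements that hold for all countable groups.

The first is Proposition~\ref{prop:field}. It attaches to each point of $\Gamma$ a random vector, taken from one finite subset of $\KK$, in a way that is approximately equivariant for the affine quasi-action of $\Gamma$. Its proof uses L\"uck's bound on the small eigenvalues of integer matrices \cite{luck}. Either these vectors escape to infinity, which forces $Q$ to be injective, or they produce an operator commuting with the right action of $Q$ that is ``localized'' near a ball in $\KK$.

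The second is a packing inequality for measures on a Hilbert space, Proposition~\ref{prop:packing}. It shows, from diagonal matrix coefficients alone, that the product of two distant translates of a localized operator is Hilbert--Schmidt. Such a product must then vanish, and this makes the index infinite.

Both statements use that the coefficients are a multiple of the regular representation. We therefore do not settle the conjecture of \cite{ckp} for non-exact groups and representations that are only mixing and weakly regular. No result of \cite{chifan} is used below. An appendix contains a proof of the form of Zimmer's injectivity theorem \cite{zimmer} that we need.

\section{Localized operators}

\subsection{Quasi-cocycles and crossed products}

Throughout, $\omega$ is a free ultrafilter on $\mathbb N$, and limits of operators along $\omega$ are taken in the weak operator topology.

In this section and the next, $\Gamma$ is a countable group and $\KK=\ell^2(\Gamma;\KK_0)$, where $\KK_0$ is a separable real Hilbert space. We let $\pi$ act on $\KK$ by left translation, and we fix a quasi-cocycle $q:\Gamma\to\KK$ with defect $D$. Note that $\|q(e)\|\leq D$, so that
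\begin{equation}\label{eq:inverse}
\|q(g^{-1})+\pi_{g^{-1}}q(g)\|\leq 2D.
\end{equation}
For $E\subset\Gamma$ we let $\chi_E$ be the projection of $\KK$ onto the vectors supported in $E$. Thus $\pi_g\chi_E=\chi_{gE}\pi_g$. The closed ball with center $\zeta$ and radius $r$ is denoted by $\Ball(\zeta,r)$. A \emph{charge} on $\KK$ is a finite, positive, finitely additive measure defined on all subsets of $\KK$.

If $(M,\tau)$ is a tracial von Neumann algebra, we view $M$ as a subspace of $L^2M$, and we write $\rho(x)\xi=\xi x$ for the right action. We use Popa's intertwining theorem in the following form (\cite[Section 2]{popastrong}, see also \cite[Theorem F.12]{bo}).

\begin{thm}[Popa]\label{thm:popa}
Let $M$ have separable predual, and let $Q\subset pMp$ and $N\subset rMr$ be von Neumann subalgebras. The following are equivalent.
\begin{enumerate}
\item $pL^2(M)r$ contains a nonzero $Q$-$N$ sub-bimodule with finite right $N$-dimension.
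\item There is no sequence $v_j\in\mathcal U(Q)$ with $\|{\rm E}_N(x^*v_jy)\|_2\to0$ for all $x,y\in pMr$.
\end{enumerate}
\end{thm}

When these conditions hold we write $Q\prec_MN$.

Now let $M=B\rtimes\Gamma$ be the crossed product of a trace preserving action on a tracial von Neumann algebra with separable predual. We have $L^2M=\bigoplus_gL^2(B)u_g$. For $f\in\ell^\infty\Gamma$ we let $\mm(f)$ act on $L^2(B)u_g$ as the scalar $f(g)$, and for $S\subset\Gamma$ we write $\mm(S)=\mm(1_S)$.

The commutant $B'\subset\BB(L^2M)$ of the left action of $B$ contains $\mm(\ell^\infty\Gamma)$ and $\rho(M)$, and is normalized by the unitaries $u_g$. Its canonical semifinite trace is
\[
\Tr(T)=\sum_{g\in\Gamma}\langle Tu_g,u_g\rangle .
\]
We say that $T$ is supported on $L^2(M)p$ if $T=\rho(p)T\rho(p)$. Taking spectral projections, and then adjoints of bimodules, Theorem~\ref{thm:popa} gives the following.

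\begin{lem}\label{lem:trace}
Suppose $Q\subset pMp$ and $Q\not\prec_MB$. If $T\in B'$ is positive, is supported on $L^2(M)p$, commutes with $\rho(Q)$, and satisfies $\Tr(T)<\infty$, then $T=0$.
\end{lem}

\subsection{A packing inequality}

The point of the next proposition is that its constant does not depend on any moment of $\nu$.

\begin{prop}\label{prop:packing}
Let $(\kappa_j)_j$ be a family of unit vectors in $\KK$ such that $\sum_j|\langle\zeta,\kappa_j\rangle|^2\leq\beta\|\zeta\|^2$ for all $\zeta\in\KK$. Let $Y_j,Z_j\subset\KK$ be nonempty sets of diameter at most $d$ such that
\[
\|z-y\|\leq L\quad\text{and}\quad\langle z-y,\kappa_j\rangle\geq2d+1\qquad(y\in Y_j,\ z\in Z_j).
\]
Set $C=\beta(L+2d)^2$. Then for every charge $\nu$ on $\KK$ we have
\[
\sum_j\min\{\nu(Y_j),\nu(Z_j)\}\leq8C(1+\log 8C)\,\nu(\KK).
\]
\end{prop}

\begin{proof}
Note that $C\geq1$. Say that a finite set $S\subset\KK$ \emph{serves} the index $j$ if there are $s,s'\in S$, $y\in Y_j$ and $z\in Z_j$ with $\|s-y\|\leq d$ and $\|s'-z\|\leq d$. In this case $\langle s'-s,\kappa_j\rangle\geq1$ and $\|s'-s\|\leq L+2d$. Hence the projection of $\kappa_j$ onto the span of $S$ has norm at least $(L+2d)^{-1}$. The squares of the norms of these projections sum to at most $\beta|S|$, and so
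\begin{equation}\label{eq:serve}
S\text{ serves at most }C|S|\text{ indices.}
\end{equation}

Set $w_j=\min\{\nu(Y_j),\nu(Z_j)\}$. It is enough to consider finitely many indices $1,\ldots,l$, ordered so that $w_1\geq\cdots\geq w_l>0$. We may then assume that $\nu$ is finitely supported, by moving the mass of each atom of the algebra generated by the sets $Y_j,Z_j$ to one of its points. Put $U_0=\emptyset$ and $U_n=\bigcup_{j\leq n}(Y_j\cup Z_j)$.

Fix $1\leq n\leq l$ and let $m=m(n)=\lfloor n/(8C)\rfloor$. Form $S_0$ by choosing one point from each of the sets $Y_j$ and $Z_j$ with $j\leq m$, so that $|S_0|\leq n/(4C)$. Form a random set $S_1$ by including each atom $\zeta\in U_n\setminus U_m$ of $\nu$ independently, with probability $1-\exp(-2\nu(\{\zeta\})/w_n)$. The expected size of $S_1$ is at most $2\nu(U_n\setminus U_m)/w_n$.

Let $j\leq n$. If $Y_j$ meets $U_m$, then some point of $Y_j$ is within distance $d$ of a point of $S_0$. Otherwise $Y_j\subset U_n\setminus U_m$, and since $\nu(Y_j)\geq w_n$, the set $S_1$ misses $Y_j$ with probability at most $e^{-2}$. The same applies to $Z_j$. Thus $S_0\cup S_1$ serves $j$ with probability at least $1-2e^{-2}>1/2$. Taking expectations in (\ref{eq:serve}) gives
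\[
\frac n2\leq\frac n4+\frac{2C}{w_n}\,\nu(U_n\setminus U_m),
\]
that is,
\[
w_n\leq\frac{8C}{n}\,\nu(U_n\setminus U_{m(n)}).
\]
A point of $U_j\setminus U_{j-1}$ lies in $U_n\setminus U_{m(n)}$ only if $j\leq n<8Cj$. The sum of $1/n$ over this range is at most $1+\log8C$, so summing over $n$ finishes the proof.
\end{proof}

\subsection{Translates of localized operators}

We keep the notation $M=B\rtimes\Gamma$.

\begin{defn}
A positive operator $T\in B'$ is \emph{$q$-localized} if there is $r>0$ with the following property: for every $x\in M$ there is a charge $\nu_x$ on $\KK$ such that
\[
\langle T(u_gx),u_gx\rangle\leq\nu_x\big(\Ball(q(g^{-1}),r)\big)\qquad(g\in\Gamma).
\]
\end{defn}

\begin{thm}\label{thm:localized}
Suppose that $q$ is unbounded. Let $P,Q\subset pMp$ be commuting von Neumann subalgebras with $Q\not\prec_MB$, and set $N=P\vee Q$. Suppose that there is a nonzero $q$-localized operator $T$ which is supported on $L^2(M)p$ and commutes with $\rho(Q)$. Then the commutant of $\rho(N)$ in $\BB(L^2(M)p)$ is not finite.
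\end{thm}

\begin{proof}
Let $r$ and $\nu_x$ be as in the definition. Fix $h\in\Gamma$ with $\|q(h)\|\geq6r+D+2$, fix $x\in\mathcal U(P)$, and set
\[
T'=\rho(x)u_hTu_h^*\rho(x)^*\in B'.
\]
Put $Y_g=\Ball(q(g^{-1}),r)$, $Z_g=\Ball(q(g^{-1}h),r)$ and $\nu=\nu_1+\nu_{x^*}$. Then
\[
a(g):=\langle Tu_g,u_g\rangle\leq\nu(Y_g),\qquad
a'(g):=\langle T'u_g,u_g\rangle\leq\nu(Z_g).
\]

Choose a unit vector $\kappa\in\KK$, supported in a finite set $E$, with $\langle q(h),\kappa\rangle\geq\|q(h)\|-1$. Let $\kappa_g=\pi_{g^{-1}}\kappa$. For $\zeta\in\KK$ we have
\[
\sum_g|\langle\zeta,\kappa_g\rangle|^2\leq\sum_g\|\chi_{g^{-1}E}\zeta\|^2=|E|\,\|\zeta\|^2.
\]
If $y\in Y_g$ and $z\in Z_g$, then $\|z-y-\pi_{g^{-1}}q(h)\|\leq2r+D$. Hence
\[
\|z-y\|\leq\|q(h)\|+2r+D\quad\text{and}\quad\langle z-y,\kappa_g\rangle\geq4r+1.
\]
Proposition~\ref{prop:packing}, with $d=2r$, now shows that $\sum_g\min\{a(g),a'(g)\}<\infty$.

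Let $G=\{g\mid a(g)\leq a'(g)\}$. Then $\Tr(\mm(G)T\mm(G))$ and $\Tr(\mm(G^c)T'\mm(G^c))$ are finite. Therefore
\[
S:=T^{1/2}T'^{1/2}=\big(T^{1/2}\mm(G)\big)T'^{1/2}+T^{1/2}\big(\mm(G^c)T'^{1/2}\big)
\]
satisfies $\Tr(S^*S)<\infty$. Both $T$ and $T'$ are supported on $L^2(M)p$ and commute with $\rho(Q)$, so $S=0$ by Lemma~\ref{lem:trace}. It follows that $T\rho(x)u_hT=0$. Since $T$ commutes with $\rho(Q)$, and the span of $\mathcal U(P)Q$ is weakly dense in $N$, we obtain
\begin{equation}\label{eq:orth}
T\rho(N)u_hT=0\qquad\text{whenever }\|q(h)\|\geq6r+D+2.
\end{equation}

Let $\HH_0\subset L^2(M)p$ be the closed span of $\rho(N)TL^2M$. It is a nonzero right $N$-module, and (\ref{eq:orth}) says that $u_h\HH_0\perp\HH_0$ for all such $h$. As $q$ is unbounded, we can choose $h_1,h_2,\ldots$ with $\|q(h_{j+1})\|\geq\|q(h_j)\|+6r+2D+2$. For $i<j$ we then have $\|q(h_i^{-1}h_j)\|\geq6r+D+2$. The spaces $u_{h_j}\HH_0$ are thus pairwise orthogonal, and they are isomorphic as right $N$-modules. So the commutant of $\rho(N)$ contains infinitely many equivalent, pairwise orthogonal, nonzero projections.
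\end{proof}

\section{Approximately equivariant fields of vectors}

The quasi-cocycle itself satisfies $\|q(sg)-\pi_sq(g)-q(s)\|\leq D$. In this section we show that, after randomizing, this inequality can almost be solved using only finitely many vectors.

\subsection{Finite subsets of the group}

The eigenvalue estimate in the next proof is the one that L\"uck introduced for his approximation theorem \cite{luck}.

\begin{lem}\label{lem:finite}
Let $F\subset\Gamma$ be finite and symmetric with $e\in F$, and let $\delta>0$. There are a finite set $E\subset\Gamma$ and $R>0$ with the following property. For every finite $S\subset\Gamma$ there is a map $b:S\to\chi_E\KK$, bounded by $R$, such that
\[
\|b(sg)-\pi_sb(g)-q(s)\|\leq D+\tfrac14
\]
for all but at most $\delta|S|$ of the pairs $(g,s)\in S\times F$ with $sg\in S$.
\end{lem}

\begin{proof}
Let $\EE=\{(g,s)\in S\times F\mid sg\in S\}$. We think of $(g,s)$ as an edge from $g$ to its terminal vertex $sg$. Define
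\[
\nabla:\ell^2S\to\ell^2\EE,\qquad\nabla f(g,s)=f(sg)-f(g).
\]
Then $\|\nabla\|^2\leq d:=4|F|$. Let $\Pi$ be the projection onto the range of $\nabla$, and let $H=1-d^{-1}\nabla\nabla^*$. Thus $0\leq H\leq1$ and $H$ commutes with $\Pi$.

The positive matrix $\nabla\nabla^*$ has integer entries and rank at most $|S|$. The product of its nonzero eigenvalues is a positive integer. For $0<t<1$, at most $|S|\log d/\log(1/t)$ of them can therefore lie in $(0,t)$. Hence
\begin{equation}\label{eq:luck}
\|H^k\Pi\|_{\rm HS}^2\leq\eta_k|S|,\qquad
\eta_k=\inf_{0<t<1}\Big(\frac{\log d}{\log(1/t)}+\Big(1-\frac td\Big)^{2k}\Big).
\end{equation}
The numbers $\eta_k$ depend only on $F$ and tend to $0$.

We also let these matrices act on $\KK$-valued functions. Set
\[
c(g,s)=q(sg)-\pi_sq(g),\qquad A=D+\max_{s\in F}\|q(s)\|,\qquad U(g)=\pi_g^{-1}q(g).
\]
Then $\nabla U(g,s)=\pi_{sg}^{-1}c(g,s)$, and so $\|\nabla U\|^2\leq A^2|F||S|$. For a finite set $E\subset\Gamma$, let $\mathbf P_E$ be the orthogonal projection on $\ell^2(\EE;\KK)$ given by
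\[
(\mathbf P_E\xi)(g,s)=\chi_{(sg)^{-1}E}\,\xi(g,s),
\]
and put $\xi_E=\mathbf P_E\nabla U$. We need two facts about $\xi_E$.

First, each element of $\Gamma$ lies in $(sg)^{-1}E$ for at most $|F||E|$ edges $(g,s)$. So the operator $\KK\to\ell^2\EE$ given by $\zeta\mapsto\langle\xi_E(\cdot),\zeta\rangle$ has norm at most $A(|F||E|)^{1/2}$. The norm of $H^k\Pi\xi_E$ is the Hilbert--Schmidt norm of the composition of this operator with $H^k\Pi$. By (\ref{eq:luck}),
\begin{equation}\label{eq:low}
\|H^k\Pi\xi_E\|^2\leq\eta_k|E|\,A^2|F||S|.
\end{equation}

Second, an entry of $H$ vanishes unless the two edges share a vertex, and in that case their terminal vertices differ on the left by an element of $F^2$. Hence $H^k\xi_E$ lies in the range of $\mathbf P_{E'}$, where $E'=F^{2k}E$. Since $\Pi\nabla U=\nabla U$, it follows that
\begin{equation}\label{eq:split}
\|H^k\xi_E\|^2\leq\langle H^k\xi_E,\xi_E\rangle
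=\langle H^k\Pi\xi_E,\nabla U\rangle-\langle H^k\xi_E,(\mathbf P_{E'}-\mathbf P_E)\nabla U\rangle.
\end{equation}

We now choose parameters, independently of $S$. Take an integer $J\geq1$ with $128A^2|F|J^{-1/2}\leq\delta$, and a finite set $E_0$ with $\|q(s)-\chi_{E_0}q(s)\|\leq1/8$ for $s\in F$. For $0\leq j<J$, choose $k_j\geq1$ with $\eta_{k_j}|E_j|\leq1/J$ and set $E_{j+1}=F^{2k_j}E_j$.

The projections $\mathbf P_{E_j}$ increase with $j$. So, given $S$, there is $j<J$ such that
\[
\|(\mathbf P_{E_{j+1}}-\mathbf P_{E_j})\nabla U\|^2\leq J^{-1}\|\nabla U\|^2.
\]
Write $k=k_j$ and $\xi=\xi_{E_j}$. From (\ref{eq:low}) and (\ref{eq:split}) we get
\[
\|H^k\xi\|^2\leq2J^{-1/2}A^2|F||S|\leq\delta|S|/64.
\]
Thus $\|(H^k\xi)(g,s)\|\leq1/8$ for all but at most $\delta|S|$ edges.

Finally, $\xi-H^k\xi=\nabla V$, where $V=d^{-1}\nabla^*\sum_{l<k}H^l\xi$. Set $b(g)=\pi_gV(g)$. The vector $V(g)$ is a linear combination of values of $\xi$ on edges with terminal vertex in $F^{2k}g$. So $b(g)$ is supported in $E_{j+1}\subset E_J$. The absolute row sums of $H$ and $\nabla^*$ are bounded in terms of $|F|$, so $\|b(g)\|$ is bounded in terms of $|F|$, $A$ and $\max_jk_j$. Moreover,
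\[
b(sg)-\pi_sb(g)=\chi_{E_j}c(g,s)-\pi_{sg}(H^k\xi)(g,s),
\]
and $\|\chi_{E_j}c(g,s)-q(s)\|\leq D+1/8$. The lemma follows with $E=E_J$.
\end{proof}

\subsection{A uniform statement}

For finitely supported probability measures $\lambda,\lambda'$ on $\KK$ and $s\in\Gamma$, let $d_s(\lambda,\lambda')$ be the minimum, over all couplings $(\zeta,\zeta')$ of $\lambda$ and $\lambda'$, of the probability that
\[
\|\zeta'-\pi_s\zeta-q(s)\|>D+1.
\]
If $\Sigma\subset\KK$ is finite, then $d_s$ is continuous and jointly convex on $\Prob(\Sigma)^2$. We combine Lemma~\ref{lem:finite} with two classical devices from the theory of amenability, namely convexity and decomposition into level sets.

\begin{prop}\label{prop:field}
For every finite $F\subset\Gamma$ and $\varepsilon>0$ there are a finite set $\Sigma\subset\KK$ of finitely supported vectors and a map $\lambda:\Gamma\to\Prob(\Sigma)$ such that
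\[
d_s(\lambda_g,\lambda_{sg})\leq\varepsilon\qquad(g\in\Gamma,\ s\in F).
\]
\end{prop}

\begin{proof}
We may assume that $F$ is symmetric and contains $e$. Let $\theta=1/(2|F|)$. Choose an integer $I\geq1$ and then $\delta>0$ so that
\[
2|F|/I+4\delta\theta^{-I}\leq\varepsilon.
\]

Projecting $\KK_0$ onto a large finite-dimensional subspace changes $q(s)$ by at most $1/4$ for $s\in F$, and does not increase the defect. Apply Lemma~\ref{lem:finite} to the projected quasi-cocycle. The resulting maps take values in one bounded finite-dimensional set, and we round them to a finite $\frac14$-net $\Sigma$ of this set. So for every finite $S\subset\Gamma$ we have a map $b_S:S\to\Sigma$ such that
\[
\|b_S(sg)-\pi_sb_S(g)-q(s)\|\leq D+1
\]
for all $(g,s)\in S\times F$ with $sg\in S$, apart from at most $\delta|S|$ pairs. We call these pairs bad for $S$.

The functions $\varphi_g(\lambda)=\sum_{s\in F}d_s(\lambda_g,\lambda_{sg})$ are convex and continuous on the compact convex set $\Prob(\Sigma)^\Gamma$. By the minimax theorem, it suffices to find, for each finitely supported $\nu\in\Prob(\Gamma)$, some $\lambda$ with $\sum_g\nu(g)\varphi_g(\lambda)\leq\varepsilon$. Given $\nu$, set
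\[
w(g)=\sum_{l\geq0}\theta^l\sum_{s_1,\ldots,s_l\in F}\nu(s_1\cdots s_lg).
\]
Then $w\geq\nu$, $\sum_gw(g)=2$, and $w(sg)\geq\theta w(g)$ for $s\in F$. When $w(g)>0$, let $\ell(g)\in\mathbb Z$ be determined by $\theta^{\ell(g)}\leq w(g)<\theta^{\ell(g)-1}$. We have $|\ell(sg)-\ell(g)|\leq1$ for $s\in F$. The sets $S_n=\{g\mid w(g)\geq\theta^n\}$ are finite, and
\[
\sum_{n\in\mathbb Z}\theta^n|S_n|=\sum_{w(g)>0}\frac{\theta^{\ell(g)}}{1-\theta}\leq4.
\]

If $w(g)>0$, let $\lambda_g$ be the law of $b_{S_n}(g)$, where $n$ is uniform in $\{\ell(g),\ldots,\ell(g)+I-1\}$. Define $\lambda_g$ arbitrarily if $w(g)=0$. The ranges of $n$ for $g$ and for $sg$ have at least $I-1$ elements in common. Coupling along them gives
\[
d_s(\lambda_g,\lambda_{sg})\leq\frac1I+\#\{n\mid\ell(g)\leq n<\ell(g)+I,\ (g,s)\text{ is bad for }S_n\}.
\]
For $n$ in this range we have $w(g)\leq\theta^{n-I}$. Therefore
\[
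\sum_g\nu(g)\varphi_g(\lambda)\leq\sum_gw(g)\varphi_g(\lambda)
\leq\frac{2|F|}{I}+\theta^{-I}\sum_n\theta^n\delta|S_n|\leq\varepsilon.\qedhere
\]
\end{proof}

\section{Commutants of nonamenable subalgebras}\label{sec:gap}

We now let $\Gamma=\Gamma_1\times\cdots\times\Gamma_k$ be a product of countable groups, where each $\Gamma_i$ has a quasi-cocycle $q_i$ into a multiple $\KK_i$ of its regular representation. We let $D$ be the largest of the defects. Given a probability measure preserving action of $\Gamma$ on a standard space $(X,\mu)$, which may be a point, we set
\[
M=L^\infty(X)\rtimes\Gamma,\qquad M_i=L^\infty(X)\rtimes\prod_{j\neq i}\Gamma_j.
\]
Then $M=M_i\rtimes\Gamma_i$, and ``$q_i$-localized'' refers to this decomposition. We view $\ell^\infty\Gamma_i$ as a subalgebra of $\ell^\infty\Gamma$, and we write $M_0\subset M$ for the algebraic crossed product.

Let $P,Q\subset pMp$ be commuting von Neumann subalgebras, with $P\not\prec_MM_i$ for all $i$. Apply Theorem~\ref{thm:popa} to $P\otimes e_{11}$ and $\bigoplus_iM_i\otimes e_{ii}$ inside $M\otimes\mathbb M_k(\mathbb C)$. This gives a single sequence $v_j\in\mathcal U(P)$ with $\|{\rm E}_{M_i}(xv_jy)\|_2\to0$ for all $x,y\in M$ and all $i$. Define
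\[
\Phi(S)=\lim_{j\to\omega}\rho(v_j)^*S\rho(v_j),\qquad S\in\BB(L^2M).
\]
The map $\Phi$ is completely positive and $M$-bimodular. Its values are supported on $L^2(M)p$, and $\Phi(1)=\rho(p)$. By the choice of $v_j$,
\begin{equation}\label{eq:finite}
\Phi(\mm(E))=0\quad\text{for every finite }E\subset\Gamma_i.
\end{equation}

The following observation is familiar from arguments involving small-at-infinity boundaries; compare \cite{ozawa,bip}.

\begin{lem}\label{lem:commute}
Let $S_n\in\BB(L^2M)$ be a bounded sequence with $\|[S_n,\rho(y_0)]\|\to0$ for all $y_0\in M_0$. Then $\lim_{n\to\omega}\Phi(S_n)$ commutes with $\rho(Q)$.
\end{lem}

\begin{proof}
Let $y\in Q$, $y_0\in M_0$, and let $x,x'$ be in the unit ball of $M$. Since $y$ commutes with each $v_j$,
\begin{align*}
|\langle[\Phi(S_n),\rho(y)]x,x'\rangle|
&=\lim_{j\to\omega}|\langle[S_n,\rho(y)](xv_j),x'v_j\rangle|\\
&\leq\|[S_n,\rho(y_0)]\|+2\|S_n\|\,\|y-y_0\|_2.
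\end{align*}
Let $n\to\omega$, and then let $y_0$ tend to $y$ in $\|\cdot\|_2$.
\end{proof}

\begin{lem}\label{lem:tight}
Suppose that $\Phi(\mm(\Omega))\neq0$, where $\Omega=\{g\in\Gamma_i\mid\|q_i(g)\|\leq R\}$ for some $i$ and $R$. Then there is a nonzero $q_i$-localized operator which is supported on $L^2(M)p$ and commutes with $\rho(Q)$.
\end{lem}

\begin{proof}
In this proof all group elements belong to $\Gamma_i$, and we write $q=q_i$. Let $F_n\ni e$ be finite symmetric sets increasing to $\Gamma_i$. Put
\[
f_n=\frac1n\sum_{l=1}^n1_{\Omega F_n^l}.
\]
Then $1_\Omega\leq f_n\leq1$, and $|f_n(gs)-f_n(g)|\leq1/n$ for $s\in F_n$. By Lemma~\ref{lem:commute}, the operator $T=\lim_{n\to\omega}\Phi(\mm(f_n))\in M_i'$ commutes with $\rho(Q)$. It is nonzero because $T\geq\Phi(\mm(\Omega))$.

Let $E\subset\Gamma_i$ be finite. For fixed $s$ we have $\|\chi_E\pi_hq(s)\|\to0$ as $h\to\infty$. Hence, for each $n$, all but finitely many $h$ in the support of $f_n$ satisfy $\|\chi_Eq(h)\|\leq R+D+1$. Using (\ref{eq:finite}) we get
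\[
T\leq\Phi\big(\mm(\{h\mid\|\chi_Eq(h)\|\leq R+D+1\})\big).
\]
Fix $g\in\Gamma_i$ and take $E=gF_n$. Since $\|\pi_g^{-1}q(gh)-q(h)+q(g^{-1})\|\leq D$, for all large $n$ we have
\[
u_g^*Tu_g\leq\Phi\big(\mm(\{h\mid\chi_{F_n}q(h)\in\Ball(q(g^{-1}),R+2D+2)\})\big).
\]
So $T$ is $q$-localized, with the charges
\[
\nu_x(Y)=\lim_{n\to\omega}\big\langle\Phi\big(\mm(\{h\mid\chi_{F_n}q(h)\in Y\})\big)x,x\big\rangle.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:gap}
In the situation above, suppose that $Q$ is not injective. Then for some $i$ there is a nonzero $q_i$-localized operator which is supported on $L^2(M)p$ and commutes with $\rho(Q)$.
\end{thm}

\begin{proof}
We assume that there is no such operator, and show that $Q$ is injective. By Lemma~\ref{lem:tight},
\begin{equation}\label{eq:escape}
\Phi\big(\mm(\{g\in\Gamma_i\mid\|q_i(g)\|\leq R\})\big)=0\quad\text{for all }i\text{ and }R.
\end{equation}

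\emph{Step 1: a u.c.p.\ map into the commutant of $\rho(Q)$.}
The contractions in this step are a variant of the weak deformations of \cite{cs}. Let $\KK$ be the complexification of $\KK_1\otimes\cdots\otimes\KK_k$. It carries a multiple $\pi$ of the regular representation of $\Gamma$, and $\ell^\infty\Gamma$ acts on it by multiplication, with $\pi_sf\pi_s^*=f(s^{-1}\,\cdot)$.

Let $x\mapsto\tilde x$ be the representation of $M_0$ on $\KK\otimes L^2M$ which sends $au_g$ to $\pi_g\otimes au_g$, for $a\in L^\infty(X)$. Let $\mathcal A$ be the $C^*$-algebra generated by $\tilde M_0$ and $\ell^\infty\Gamma=\ell^\infty\Gamma\otimes1$. It is the closed span of the products $f\tilde x$, and it commutes with $1\otimes\rho(M)$.

For $g=(g_1,\ldots,g_k)$ set
\[
\eta_n(g)=\bigotimes_{i=1}^k\frac{q_i(g_i)}{\max\{n,\|q_i(g_i)\|\}}.
\]
Define a contraction $W_n:L^2M\to\KK\otimes L^2M$ by $W_n\xi=\eta_n(g)\otimes\xi$ for $\xi\in L^2(X)u_g$. The map $\zeta\mapsto\zeta/\max\{n,\|\zeta\|\}$ is $\frac1n$-Lipschitz. So $\sup_g\|\eta_n(sgt)-\pi_s\eta_n(g)\|\to0$ for all $s,t\in\Gamma$, and hence for $x\in M_0$,
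\[
\|W_nx-\tilde xW_n\|\to0,\qquad\|W_n\rho(x)-(1\otimes\rho(x))W_n\|\to0.
\]
Define
\[
\Theta:\mathcal A\to\BB(L^2(M)p),\qquad\Theta(a)=\lim_{n\to\omega}\Phi(W_n^*aW_n).
\]
This map is completely positive, and it is unital by (\ref{eq:escape}). It satisfies $\Theta(\tilde xa\tilde y)=x\Theta(a)y$ for $x,y\in M_0$. By Lemma~\ref{lem:commute} its range commutes with $\rho(Q)$.

\emph{Step 2: the fields of vectors escape to infinity.}
Fix $i$. In this step all group elements belong to $\Gamma_i$. Apply Proposition~\ref{prop:field} to $q_i$, with $\varepsilon=1/n$ and with finite sets increasing to $\Gamma_i$, and call the resulting maps $\lambda^n$. For $R>0$ set
\[
f_{n,R}(h)=\lambda^n_h(\Ball(0,R)),\qquad T_R=\lim_{n\to\omega}\Theta(f_{n,R}).
\]
We extend $T_R$ by zero to $L^2M$. It is positive and commutes with $M_i$ and with $\rho(Q)$. Fix $g$. By (\ref{eq:inverse}), for $n$ large and all $h$ we have
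\[
f_{n,R}(gh)\leq\lambda^n_h\big(\Ball(q_i(g^{-1}),R+3D+1)\big)+\tfrac1n.
\]
Since $u_g^*\Theta(f)u_g=\Theta(f(g\,\cdot))$, it follows that $T_R$ is $q_i$-localized, with the charges
\[
\nu_x(Y)=\lim_{n\to\omega}\big\langle\Theta\big(h\mapsto\lambda^n_h(Y)\big)xp,xp\big\rangle.
\]
By our assumption, $T_R=0$ for every $R$.

For $0\neq\zeta\in\KK_i$ let $[\zeta]\in\Prob(\Gamma_i)$ be given by $[\zeta](t)=\|\zeta(t)\|^2/\|\zeta\|^2$, and let $[0]=\delta_e$. If $\zeta\neq0$, then $[\pi_s\zeta]=s[\zeta]$ and $\|[\zeta']-[\zeta]\|_1\leq4\|\zeta'-\zeta\|/\|\zeta\|$. Put
\[
\mu^{n,i}_h=\int[\zeta]\,d\lambda^n_h(\zeta).
\]
For fixed $n$ these measures are supported in one finite set. For fixed $s$, all large $n$, and all $h$ and $R$, the coupling of $\lambda^n_h$ and $\lambda^n_{sh}$ gives
\[
\|\mu^{n,i}_{sh}-s\mu^{n,i}_h\|_1\leq\frac2n+2f_{n,R}(h)+\frac{4(\|q_i(s)\|+D+1)}{R}.
\]

\emph{Step 3: injectivity.}
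For $g\in\Gamma$ let $\mu^n_g=\mu^{n,1}_{g_1}\times\cdots\times\mu^{n,k}_{g_k}$, and for $s\in\Gamma$ let $\Delta_{n,s}(g)=\|\mu^n_{sg}-s\mu^n_g\|_1$. Apply $\Theta$ to the last inequality, sum over $i$, let $n\to\omega$, and then let $R\to\infty$. We obtain
\begin{equation}\label{eq:reiter}
\lim_{n\to\omega}\Theta(\Delta_{n,s})=0\qquad(s\in\Gamma).
\end{equation}

Let $\Theta=V^*\sigma(\cdot)V$ be the minimal Stinespring dilation, where $V:L^2(M)p\to\HH$ is an isometry, and set $\mathcal N=\sigma(\mathcal A)''$. As $\tilde M_0$ lies in the multiplicative domain of $\Theta$, we have $\sigma(\tilde x)V=Vx$ for $x\in M_0$. Hence the vectors $\sigma(f)V\xi$, with $f\in\ell^\infty\Gamma$, are total in $\HH$. For such a vector,
\[
0\leq\langle\sigma(\Delta_{n,s})\sigma(f)V\xi,\sigma(f)V\xi\rangle\leq\|f\|^2\langle\Theta(\Delta_{n,s})\xi,\xi\rangle.
\]
Since $0\leq\Delta_{n,s}\leq2$, (\ref{eq:reiter}) gives $\lim_{n\to\omega}\sigma(\Delta_{n,s})=0$. The von Neumann algebra $\mathcal C$ generated by the images of $\ell^\infty\Gamma$ and $L^\infty(X)$ is abelian. It is normalized by the unitaries $\sigma(\tilde u_s)$, and together with them it generates $\mathcal N$. By Lemma~\ref{lem:zimmer}, $\mathcal N$ is injective.

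The map $a\mapsto V^*aV$ is a normal $*$-homomorphism from $\sigma(\tilde M_0)''$ onto the image of $M$ in $\BB(L^2(M)p)$. It restricts to an isomorphism on a direct summand. So there is a $*$-homomorphism $\iota:M\to\mathcal N$, possibly non-unital, such that $V^*\iota(x)V$ is left multiplication by $x$.

The space $V^*\mathcal NV$ commutes with $\rho(Q)$. Compressing it to $L^2Q\subset L^2(M)p$ therefore gives a u.c.p.\ map $\Psi:\mathcal N\to Q$, and $\Psi(\iota(y))=y$ for $y\in Q$. Thus the identity map of $Q$ factors through an injective von Neumann algebra by completely positive contractions, and $Q$ is injective.
\end{proof}

\section{Primeness and unique prime factorization}

We keep the notation $M$ and $M_i$ from Section~\ref{sec:gap}.

\begin{thm}\label{thm:main}
Suppose that $\Gamma_1,\ldots,\Gamma_k\in\mathcal D$. Let $P,Q\subset pMp$ be commuting von Neumann subalgebras such that $M\prec_MP\vee Q$. Then for some $i$ we have $P\prec_MM_i$ or $Q\prec_MM_i$.
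\end{thm}

\begin{proof}
Suppose that the conclusion fails, and set $N=P\vee Q$. There is a nonzero $M$-$N$ sub-bimodule of $L^2(M)p$ with finite right $N$-dimension. It has the form $L^2(M)p'$ for a projection $p'\in N'\cap pMp$. The conclusion also fails for $Pp'$ and $Qp'$. Replacing $p$ by $p'$, we may therefore assume that the commutant $\mathcal R$ of $\rho(N)$ in $\BB(L^2(M)p)$ is finite.

If $P$ and $Q$ were both injective, then $N$ and $\mathcal R$ would be injective. Composing a conditional expectation onto $\mathcal R$ with a tracial state, we would get a state $\varphi$ on $\BB(L^2(M)p)$ invariant under conjugation by each $u_g$. Then $f\mapsto\varphi(\rho(p)\mm(f)\rho(p))$ would be an invariant mean on $\Gamma$, which is impossible. By symmetry, we may assume that $Q$ is not injective.

Choose each $q_i$ to be unbounded. By Theorem~\ref{thm:gap}, for some $i$ there is a nonzero $q_i$-localized operator which is supported on $L^2(M)p$ and commutes with $\rho(Q)$. Since $Q\not\prec_MM_i$, Theorem~\ref{thm:localized} applies to $M=M_i\rtimes\Gamma_i$. It shows that $\mathcal R$ is not finite, a contradiction.
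\end{proof}

\begin{cor}\label{cor:index}
Let $\Gamma\in\mathcal D$, let $p\in L\Gamma$ be a nonzero projection, and let $P,Q\subset pL\Gamma p$ be commuting diffuse von Neumann subalgebras. Then $L\Gamma\not\prec_{L\Gamma}P\vee Q$, and $P\vee Q$ has infinite Pimsner--Popa index in $pL\Gamma p$. If $\Gamma$ is icc, then $L\Gamma$ is prime.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} with $k=1$ and $X$ a point. Then $M_1=\mathbb C$, and no diffuse algebra intertwines into $\mathbb C$. This proves the first assertion. If $N\subset pL\Gamma p$ has finite index, then $pL\Gamma p\prec_{pL\Gamma p}N$ (see \cite[Section 2.2]{ckp}), and hence $L\Gamma\prec_{L\Gamma}N$. The remaining assertions follow.
\end{proof}

\begin{cor}\label{cor:actions}
If $\Gamma\in\mathcal D$ and $\Gamma\curvearrowright(X,\mu)$ is free, ergodic and probability measure preserving, then $L^\infty(X)\rtimes\Gamma$ is prime.
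\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} with $k=1$. A II$_1$ factor does not intertwine into the abelian algebra $M_1=L^\infty(X)$.
\end{proof}

The last corollary is deduced as in the work of Ozawa and Popa, by means of \cite[Proposition 12]{op}. That result says the following. If $M=N_1\ovt N_2$ and $P\subset M$ are II$_1$ factors, $P'\cap M$ is a factor, and $P\prec_MN_1$, then there are a decomposition $M=N_1^t\ovt N_2^{1/t}$ and $u\in\mathcal U(M)$ with $uPu^*\subset N_1^t$.

\begin{cor}\label{cor:upf}
Let $\Gamma_1,\ldots,\Gamma_k\in\mathcal D$ be icc, and suppose that $M=L(\Gamma_1\times\cdots\times\Gamma_k)=P\ovt Q$ for II$_1$ factors $P$ and $Q$. Then there are a partition $\{1,\ldots,k\}=I\sqcup J$ into nonempty sets, a decomposition $M=(L\Gamma_I)^t\ovt(L\Gamma_J)^{1/t}$, and $u\in\mathcal U(M)$, such that
\[
uPu^*=(L\Gamma_I)^t\quad\text{and}\quad uQu^*=(L\Gamma_J)^{1/t}.
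\]
\end{cor}

\begin{proof}
We use induction on $k$. For $k=1$ there is no such decomposition, by Corollary~\ref{cor:index}. Let $k\geq2$. By Theorem~\ref{thm:main} and symmetry we may assume that $P\prec_MM_i$ for some $i$. After a unitary conjugation we then have $P\subset M_i^t$, where $M=M_i^t\ovt(L\Gamma_i)^{1/t}$.

Set $Q_0=P'\cap M_i^t$. Then $Q=P'\cap M=Q_0\ovt(L\Gamma_i)^{1/t}$, so $Q_0$ is a factor and $M_i^t=P\ovt Q_0$. If $Q_0$ is a matrix algebra, we absorb it into the amplification and take $J=\{i\}$. Otherwise we apply the induction hypothesis to $M_i=P^{1/t}\ovt Q_0$, amplify by $t$, and add $i$ to the set corresponding to $Q_0$.
\end{proof}

\appendix
\section{Amenable actions and injectivity}

Zimmer showed that crossed products of amenable actions are injective \cite{zimmer}. We used the well-known version of this fact for arbitrary covariant representations, which we prove here.

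\begin{lem}\label{lem:zimmer}
Let $v:\Gamma\to\mathcal U(\HH)$ be a representation which normalizes an abelian von Neumann algebra $\mathcal C$. Let $\sigma:\ell^\infty\Gamma\to\mathcal C$ be a unital $*$-homomorphism with $v_s\sigma(f)v_s^*=\sigma(f(s^{-1}\,\cdot))$. Suppose that there are finite sets $E_n\subset\Gamma$ and maps $\mu^n:\Gamma\to\Prob(E_n)$ such that the functions $\Delta_{n,s}(g)=\|\mu^n_{sg}-s\mu^n_g\|_1$ satisfy $\lim_{n\to\omega}\sigma(\Delta_{n,s})=0$ for every $s$. Then $\mathcal N=(\mathcal C\cup v(\Gamma))''$ is injective.
\end{lem}

\begin{proof}
For $S\in\mathcal C'$ set
\[
\Psi_n(S)=\sum_{t\in E_n}\sigma\big(g\mapsto\mu^n_g(t)\big)\,v_tSv_t^*.
\]
Each $v_tSv_t^*$ commutes with $\mathcal C$, so $\Psi_n:\mathcal C'\to\mathcal C'$ is a u.c.p.\ map. It restricts to the identity on $\mathcal N'$. For $s\in\Gamma$ we have
\[
v_s\Psi_n(S)v_s^*-\Psi_n(S)=\sum_t\sigma(a_t)\,v_tSv_t^*,
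\]
where $a_t(g)=\mu^n_{s^{-1}g}(s^{-1}t)-\mu^n_g(t)$. The sum is finite, and $\sum_t|a_t|=\Delta_{n,s^{-1}}$. Hence for $\xi\in\HH$,
\[
|\langle(v_s\Psi_n(S)v_s^*-\Psi_n(S))\xi,\xi\rangle|\leq\|S\|\,\langle\sigma(\Delta_{n,s^{-1}})\xi,\xi\rangle.
\]
It follows that $\lim_{n\to\omega}\Psi_n$ is a conditional expectation from $\mathcal C'$ onto $\mathcal N'$. As $\mathcal C'$ is of type I, $\mathcal N'$ is injective, and therefore so is $\mathcal N$.
\end{proof}

\begin{thebibliography}{CKP16}

\bibitem[BIP21]{bip} R.~Boutonnet, A.~Ioana and J.~Peterson, \emph{Properly proximal groups and their von Neumann algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{54} (2021).

\bibitem[BO08]{bo} N.~P. Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Graduate Studies in Mathematics \textbf{88}, Amer. Math. Soc., 2008.

\bibitem[Chi26]{chifan} I.~Chifan, \emph{Primeness for von Neumann algebras arising from negatively curved groups}, preprint, arXiv:2612.21612.

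\bibitem[CKP16]{ckp} I.~Chifan, Y.~Kida and S.~Pant, \emph{Primeness results for von Neumann algebras associated with surface braid groups}, Int. Math. Res. Not. (2016), arXiv:1412.8025.

\bibitem[CS13]{cs} I.~Chifan and T.~Sinclair, \emph{On the structural theory of II$_1$ factors of negatively curved groups}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013), arXiv:1103.4299.

\bibitem[CSU16]{csu} I.~Chifan, T.~Sinclair and B.~Udrea, \emph{Inner amenability for groups and central sequences in factors}, Ergodic Theory Dynam. Systems \textbf{36} (2016), arXiv:1307.5002.

\bibitem[Ge98]{ge} L.~Ge, \emph{Applications of free entropy to finite von Neumann algebras, II}, Ann. of Math. \textbf{147} (1998).

\bibitem[HO13]{hullosin} M.~Hull and D.~Osin, \emph{Induced quasicocycles on groups with hyperbolically embedded subgroups}, Algebr. Geom. Topol. \textbf{13} (2013).

\bibitem[L\"uc94]{luck} W.~L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. \textbf{4} (1994).

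\bibitem[Oza04]{ozawa} N.~Ozawa, \emph{Solid von Neumann algebras}, Acta Math. \textbf{192} (2004).

\bibitem[OP04]{op} N.~Ozawa and S.~Popa, \emph{Some prime factorization results for type II$_1$ factors}, Invent. Math. \textbf{156} (2004).

\bibitem[Pet09]{peterson} J.~Peterson, \emph{$L^2$-rigidity in von Neumann algebras}, Invent. Math. \textbf{175} (2009).

\bibitem[Pop83]{popaorth} S.~Popa, \emph{Orthogonal pairs of $*$-subalgebras in finite von Neumann algebras}, J. Operator Theory \textbf{9} (1983).

\bibitem[Pop06]{popastrong} S.~Popa, \emph{Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I}, Invent. Math. \textbf{165} (2006).

\bibitem[Pop07]{popagap} S.~Popa, \emph{On Ozawa's property for free group factors}, Int. Math. Res. Not. (2007).

\bibitem[Tho09]{thom} A.~Thom, \emph{Low degree bounded cohomology and $L^2$-invariants for negatively curved groups}, Groups Geom. Dyn. \textbf{3} (2009).

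\bibitem[Zim77]{zimmer} R.~J. Zimmer, \emph{Hyperfinite factors and amenable ergodic actions}, Invent. Math. \textbf{41} (1977).

\end{thebibliography}

\end{document}
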